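# Roth's and Schmidt's theorems over fields generated by numbers of low complexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathbf L$ be a field generated by real numbers each of which has, in some integer base, an expansion of linear complexity. We first show that $\mathbf L$ is linearly disjoint from $\overline{\mathbb Q}$. Our main result extends the theorems of Roth, Ridout, Schmidt and Schlickewei from $\overline{\mathbb Q}$ to the compositum $\mathbf L\overline{\mathbb Q}$, with the same exponents, when linear independence over $\mathbb Q$ is replaced by linear independence over $\mathbf L$. Schmidt's criterion for systems of linear forms extends as well. In particular, the sum of a real irrational algebraic number and any Sturmian or automatic number has irrationality exponent $2$.

## 1. Introduction

An infinite word has *linear complexity* if the number $p(n)$ of its factors of length $n$ is $O(n)$. The simplest aperiodic examples are the Sturmian words, for which $p(n)=n+1$. Automatic words and natural codings of interval exchanges also have linear complexity. We study rational approximation to numbers built from algebraic numbers and from numbers whose digits form such words.

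For an irrational real number $\theta$, let $\mu(\theta)$ denote its irrationality exponent, that is, the supremum of the $\mu$ for which $|\theta-p/q|<q^{-\mu}$ has infinitely many rational solutions. Roth [20] proved that $\mu(\theta)=2$ when $\theta$ is algebraic. His theorem was refined by Ridout [18], and extended to linear forms by Schmidt [23] and Schlickewei [22].

Numbers with simple digits behave very differently. Bugeaud and Laurent [10], extending work of Böhmer [6], expressed the irrationality exponent of every Sturmian number in terms of its slope and intercept. This exponent always exceeds $2.5$, by a theorem of Bugeaud and Kim [9], and it is infinite when the slope has unbounded partial quotients.

Much work has gone into showing that no irrational number belongs to both families. Ferenczi and Mauduit [15] proved that Sturmian numbers are transcendental, and Adamczewski and Bugeaud [1] did so for all irrational numbers of linear complexity. Morphic words of exponential growth are treated in [3], and algebraic bases in [16, 17]. For a recent quantitative form of [1], see [25]. Using Mahler's method, Adamczewski and Faverjon [4, 5] described the linear and algebraic relations between values of Mahler functions.

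These results do not determine how well a number such as $\sqrt2+\xi$, with $\xi$ Sturmian, can be approximated by rationals. The transcendence measures of [2] show only that its exponent is finite when $\xi$ is not a Liouville number. One may replace $\xi$ by a rational approximation and regard the sum as a moving target. But the Subspace Theorem with moving targets [21] requires the logarithmic height of the target to be negligible compared with that of $p/q$, and here the two are in general comparable.

Our main result, Theorem 2.4, gives the optimal exponent for such numbers and for linear forms in them. Any finite number of words and bases may be combined by field operations. The method also gives, in Theorem 2.3, an extension of the transcendence theorems of [1, 3] from the numbers themselves to the field that they generate.

The proofs rely on the classical Subspace Theorem. We multiply the linear form by a large, almost invariant, space of monomials. This device is due to Steinmetz [24] and was used by Ru and Vojta [21]. For monomials in $S$-units it appears in the work of Corvaja and Zannier [12]. We measure filtrations as Faltings and Wüstholz [13] do, and we use ultrapowers in the spirit of Robinson and Roquette [19]. The new step is Proposition 5.3, which compares a linear form with its Galois conjugates. It requires no information on the algebraic relations between the monomials, and therefore no zero estimate.

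## 2. Results

We begin with the property of expansions that we use. If $S$ is a finite set of primes, an *$S$-unit* is a nonzero rational number whose numerator and denominator have all their prime factors in $S$.

**Definition 2.1.** For positive reals $K,C,\delta,N$, let $\mathcal E(S,K,C,\delta;N)$ be the set of rational numbers
$$\frac{w_1u_1+\dots+w_mu_m}{w_0},\qquad 0\le m\le C,$$
where

* the $u_i$ are $S$-units with numerator and denominator at most $e^{CN}$ in absolute value;
* $w_0,\dots,w_m$ are nonzero integers of absolute value at most $e^{\delta N}$, which take at most $K$ distinct values.

A real number $\xi$ is *compressible* if there exist $S$ and $K$ with the following property: for every $\delta>0$ there is $C$ such that, for all large $N$, some element of $\mathcal E(S,K,C,\delta;N)$ lies within $e^{-N}$ of $\xi$.

It is essential that $K$ does not depend on $\delta$.

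**Proposition 2.2.** *The compressible numbers form a ring containing $\mathbb Q$. For every rational $r$ with $0<|r|<1$, this ring contains:*

(i) *$\sum_{i\ge1}a_ir^i$, if $(a_i)$ is a word of linear complexity with integer letters;*

(ii) *$\sum_{i\ge1}a_ir^i$, if $(a_i)$ is a coding by integers of a fixed point $\varphi^\infty(c)$ of a morphism on a finite alphabet, with $|\varphi^j(c)|$ growing exponentially;*

(iii) *the coordinates of $\mathbf f(r)$, if $\mathbf f\in\mathbb Q[[z]]^m$ has radius of convergence greater than $|r|$ and satisfies $\mathbf f(z)=A(z)\mathbf f(z^g)$, where $g\ge2$ and $A$ is a matrix over $\mathbb Q(z)$ with no pole at any point $r^{g^j}$, $j\ge0$.*

Throughout the paper, $\mathbf L$ is the subfield of $\mathbb R$ generated by an arbitrary set of compressible numbers, and $\mathbf L\overline{\mathbb Q}$ is its compositum with $\overline{\mathbb Q}$ in $\mathbb C$. For example, $\mathbf L$ may be generated by one Sturmian number, or by all numbers of linear complexity in all bases.

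**Theorem 2.3.** *The fields $\mathbf L$ and $\overline{\mathbb Q}$ are linearly disjoint over $\mathbb Q$. In particular, every element of $\mathbf L$ is rational or transcendental.*

Thus $\sqrt2$ cannot be obtained by the four operations from Sturmian and automatic numbers, whatever their bases. For values of Mahler functions with the same $g$ at a single point, Theorem 2.3 follows from [4]; see [5] for several points.

We now state the main result. Write $|\mathbf x|=\max|x_i|$. For a nonzero integer $x$, let $[x]_S$ be its largest positive divisor having no prime factor in $S$.

**Theorem 2.4.** *Let $\theta_1,\dots,\theta_n\in\mathbf L\overline{\mathbb Q}$ be linearly independent over $\mathbf L$. Let $S$ be a finite set of primes and let $\varepsilon>0$. Then only finitely many $\mathbf x\in\mathbb Z^n$ with nonzero coordinates satisfy*
$$|\theta_1x_1+\dots+\theta_nx_n|\;[x_1]_S\cdots[x_n]_S<|\mathbf x|^{1-\varepsilon}.\tag{2.1}$$
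*In particular, $|\theta_1x_1+\dots+\theta_nx_n|\gg|\mathbf x|^{-n+1-\varepsilon}$ for all nonzero $\mathbf x\in\mathbb Z^n$.*

For $\mathbf L=\mathbb Q$ this is the theorem of Schmidt and Schlickewei. For real $\theta_i$, the exponent $n-1$ is best possible by Dirichlet's theorem. Independence over $\mathbb Q$ would not be enough, as the pair $(1,\xi)$ with $\xi$ Sturmian shows.

Let $w_d$ and $w_d^*$ be the exponents of Mahler and Koksma; see [8].

**Corollary 2.5.** *Let $\theta$ be a real element of $\mathbf L\overline{\mathbb Q}$ of degree $m\ge2$ over $\mathbf L$. Then*
$$\mu(\theta)=2\qquad\text{and}\qquad w_d(\theta)=w_d^*(\theta)=d\quad(1\le d<m).$$
*This applies to $\alpha+\xi$ and $\alpha\xi$, for every real algebraic $\alpha$ of degree $m$ and every nonzero $\xi\in\mathbf L$.*

*If $\xi$ is an irrational compressible number and $\phi$ is a rational function with real algebraic coefficients, not in $\mathbb Q(X)$, then $\mu(\phi(\xi))=2$.*

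For instance, the number $\xi$ whose binary digits form the Fibonacci word has exponent $(3+\sqrt5)/2$, while $\xi+\sqrt2$ and $\xi\sqrt2$ have exponent $2$. Liouville numbers are allowed: the number $2^{1/m}+\sum_{j\ge1}10^{-j!}$ satisfies $w_d=d$ for $d<m$, although $w_m=\infty$.

In Ridout's theorem, the powers of $b$ may be replaced by arbitrary integers with simple digits. We write $\|\cdot\|$ for the distance to the nearest integer.

**Theorem 2.6.** *Let $\theta$ be a real element of $\mathbf L\overline{\mathbb Q}$ not in $\mathbf L$, for instance a real irrational algebraic number. Let $b\ge2$ and $A\ge1$ be integers and let $\varepsilon>0$. Consider the positive integers $q$ whose word of base-$b$ digits has at most $An$ factors of length $n$, for every $n\ge1$. Only finitely many of them satisfy $\|q\theta\|<q^{-\varepsilon}$.*

Hence only finitely many of these integers are denominators of convergents to $\theta$. For earlier results on the digits of convergents to algebraic numbers, see [11].

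Our last result concerns systems. Let $L_1,\dots,L_n$ be linearly independent linear forms in $n$ variables, and let $c_1,\dots,c_n$ be real. For a subspace $E$ of $\mathbb C^n$, put
$$c(E)=\min\Big\{\sum_{i\in I}c_i:\ (L_i|_E)_{i\in I}\text{ is a basis of the dual of }E\Big\}.$$

**Theorem 2.7.** *Assume that the $L_i$ have coefficients in $\mathbf L\overline{\mathbb Q}$ and that $c(E)<0$ for every nonzero subspace $E$ defined over $\mathbf L$. Then, for all large $Q$, the system*
$$|L_i(\mathbf x)|\le Q^{c_i},\qquad 1\le i\le n,$$
*has no nonzero solution in $\mathbb Z^n$.*

For $\mathbf L=\mathbb Q$ this is Schmidt's criterion for Roth systems [23, Chapter VI].

The bounds obtained are ineffective. Our results do not determine the exponents of the elements of $\mathbf L$ itself. Nor do they reach the whole algebraic closure of $\mathbf L$: we do not know whether $\mu(\sqrt\xi)=2$ for a Sturmian number $\xi$.

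Section 3 is combinatorial and proves Proposition 2.2. In Section 4 we restate the Subspace Theorem as an inequality between volumes. Section 5 contains the comparison of conjugates and the proofs of Theorems 2.3 and 2.4. Theorem 2.7 is proved in Section 6, and the other statements in Section 7.

## 3. Compressible numbers

A word of linear complexity is built, at each scale, from boundedly many blocks; compare [14]. We need the following form of this fact.

**Lemma 3.1.** *Let $A,\ell,M$ be positive integers, and let $a_1a_2\dots$ be an infinite word with $p(n)\le An$ for all $n\ge1$. There is a set of at most $6A+5$ words, each of length at most $2A\ell$, such that $a_1\dots a_M$ is a concatenation of at most $(4A+4)(2M/\ell+1)$ powers of these words.*

*Proof.* Since $p(2\ell)\le2A\ell$, some $n$ with $\ell\le n<2\ell$ satisfies $p(n+1)-p(n)\le2A$. Put $X_t=a_{t+1}\dots a_{t+n}$. Mark the following factors of length $n$: the prefix $X_0$, one factor occurring infinitely often, and all factors with at least two right extensions. At most $2A+2$ factors are marked, and together they have at most $4A+2$ right extensions. Call $t$ marked if $X_t$ is marked.

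Let $t<t'$ be consecutive marked positions. An unmarked factor has a unique right extension, so $a_{t+1}\dots a_{t'}$ is determined by $a_{t+1}\dots a_{t+n+1}$. There are thus at most $4A+2$ such *connecting words*. The factors $X_s$ with $t<s<t'$ are distinct, since otherwise the sequence $(X_s)$ would cycle through unmarked factors forever. Hence $t'-t\le p(n)\le2A\ell$.

For a marked factor $X$, let $\pi$ be its least period and $P_X$ its prefix of length $\pi$. We claim that
$$X_t=X_{t+s}=X,\quad 0<s\le n/2\quad\Longrightarrow\quad \pi\le s\ \text{ and }\ X_{t+\pi}=X.\tag{3.1}$$
Indeed, $s$ is a period of $X$, so $\pi$ divides $s$ by the theorem of Fine and Wilf. The word $a_{t+1}\dots a_{t+s+n}$ has period $s$ and begins with $P_X^{s/\pi}$, so it has period $\pi$.

Start from $t_0=0$. Given a marked $t_i\le M$, put $X=X_{t_i}$. Let $e\ge0$ be maximal such that $t_i+e\pi\le M$ and $X_{t_i+j\pi}=X$ for $0\le j\le e$. Put $t_i^*=t_i+e\pi$, and let $t_{i+1}$ be the first marked position after $t_i^*$. Stop as soon as $t_{i+1}>M$.

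This cuts $a_1\dots a_M$ into powers $P_X^e$, connecting words, and one final word of length less than $2A\ell$. If $i<j$, $t_j\le M$ and $X_{t_i}=X_{t_j}$, then $t_j-t_i^*>n/2$ by (3.1) and the maximality of $e$. So each marked factor occurs at most $2M/\ell+1$ times among the $X_{t_i}$ with $t_i\le M$. The lemma follows. ∎

For a nonempty word $U=b_1\dots b_s$ with integer letters, put $U(r)=\sum b_ir^i$. If $r\ne0,\pm1$, an occurrence of $U^e$ after position $t$ contributes
$$\frac{U(r)}{1-r^{s}}\,\big(r^t-r^{t+es}\big)\tag{3.2}$$
to the sum $\sum a_ir^i$.

**Lemma 3.2.** *Let $r\ne\pm1$ be an $S$-unit, let $A,B$ be positive integers, and let $c,\delta>0$. There is $C$ such that, for all large $N$, all $M\le cN$, and all integer words $(a_i)$ with $|a_i|\le B$ and $p(n)\le An$ for every $n\ge1$, we have*
$$\sum_{i=1}^Ma_ir^i\in\mathcal E(S,6A+6,C,\delta;N).$$

*Proof.* Apply Lemma 3.1 and (3.2). Write the at most $6A+5$ fractions $U(r)/(1-r^{|U|})$ over a common denominator. This denominator and the numerators are at most $e^{c'\ell}$ in absolute value, where $c'$ depends only on $r,A,B$. Take $\ell=\lfloor\delta N/c'\rfloor$. Then $M/\ell$ is bounded, and so is the number of terms. ∎

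*Proof of Proposition 2.2.* Rational numbers are clearly compressible. Sums and products of two elements of $\mathcal E(S,K,C,\delta;N)$ belong to $\mathcal E(S,K^2,C',2\delta;N)$, with $C'$ depending only on $C$. The error of approximation is multiplied by a constant, which is absorbed by increasing $N$ by a constant. Since $-1$ is an $S$-unit, the compressible numbers form a ring.

For (i), truncate the series at $M=\lfloor cN\rfloor$, with $c$ large, and apply Lemma 3.2.

For (ii), exponential growth means that $|\varphi^j(c)|\asymp j^m\rho^j$ for some $m\ge0$ and $\rho>1$. Choose $s$ such that $\varphi^s(c)$ contains every letter of the fixed point. With $M$ as above, let $j$ be minimal with $|\varphi^j(c)|\ge M$. For fixed $i$ and large $N$, the word $\varphi^j(c)$ is a concatenation of $|\varphi^i(c)|$ words $\varphi^{j-i}(a)$, with $a$ a letter. These words have length at most $|\varphi^{j-i+s}(c)|\ll\rho^{-i}N$, and the number of distinct ones is bounded by the size of the alphabet. It suffices to take $i$ large in terms of $\delta$.

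For (iii), write
$$\mathbf f(r)=A(r)A(r^g)\cdots A(r^{g^{j-1}})\,\mathbf f(r^{g^j}).$$
The entries of the matrix product can be written over a common denominator, with this denominator and all numerators bounded by $\exp(c'g^j)$. We may assume $\delta\le1$. Take $j$ maximal with $c'g^j\le\delta N/2$. Truncating the Taylor series of $\mathbf f$ at an order which depends on $\delta$ but not on $N$ gives $\mathbf f(r^{g^j})$ to within $e^{-2N}$. After multiplication by a fixed integer, each coordinate of this truncation is a sum of boundedly many terms $\pm r^t$ with $t=O(N)$. This gives the required form, with $K=m+1$. ∎

## 4. Volumes and the Subspace Theorem

Let $E$ be a finite-dimensional vector space. A *valuation* on $E$ is a map $v:E\to\mathbb R\cup\{\infty\}$, infinite exactly at $0$, such that every set $E_t=\{y:v(y)\ge t\}$ is a subspace. Its *volume* is
$$\operatorname{vol}(E,v)=T\dim E+\int_T^\infty\dim E_t\,dt,$$
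where $T$ is any real number below all values of $v$. Every basis $(y_i)$ satisfies
$$\sum_iv(y_i)\le\operatorname{vol}(E,v),\tag{4.1}$$
with equality for a basis adapted to the flag $(E_t)$.

**Lemma 4.1.** *Let $v'\le v$ be two valuations on $E$, and let $F$ be a subspace. Then*
$$0\le\operatorname{vol}(F,v)-\operatorname{vol}(F,v')\le\operatorname{vol}(E,v)-\operatorname{vol}(E,v').$$

*Proof.* Let $E_t'\subset E_t$ be the two filtrations. The quotient $(F\cap E_t)/(F\cap E'_t)$ embeds in $E_t/E'_t$. Compare dimensions and integrate. ∎

We shall argue by contradiction with sequences of solutions. To avoid repeated extraction of subsequences, fix a non-principal ultrafilter on the positive integers. A property holds for *most* $\nu$ if it holds on a member of the ultrafilter. All limits are taken along the ultrafilter.

Let $N=(N_\nu)$ be a sequence of positive reals tending to infinity. Let $\mathcal K$ be the field of sequences of rational numbers whose numerators and denominators are $e^{O(N_\nu)}$, two sequences being identified if they agree for most $\nu$. An element of $\mathcal K$ is called an integer, an $S$-integer or an $S$-unit if most of its terms are. Inequalities between sequences are understood in the same way, and we usually omit the index $\nu$.

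Let $k\subset\mathbb C$ be a Galois number field, with group $G$ and $\mathbb Q$-basis $\omega_1,\dots,\omega_d$. For a $\mathbb Q$-subspace $U$ of $\mathcal K$, put
$$U_k=U\otimes_{\mathbb Q}k=\omega_1U\oplus\dots\oplus\omega_dU.$$
We view $\mathcal K_k$ as a field of sequences of elements of $k$, on which $G$ acts. Put
$$v(y)=-\lim\frac{\log|y_\nu|}{N_\nu}\quad(y\in\mathcal K_k),\qquad v_p(y)=-\lim\frac{\log|y_\nu|_p}{N_\nu}\quad(y\in\mathcal K).$$
These limits are finite for $y\ne0$; for $v$, this follows by considering the norm of $y$. They define valuations of fields, trivial on $k$ and on $\mathbb Q$ respectively. Given a finite set of primes $S$, put
$$\lambda(y)=-v(y)-\sum_{p\in S}v_p(y),\qquad y\in\mathcal K^\times.$$
Then $\lambda(yy')=\lambda(y)+\lambda(y')$, and $\lambda$ vanishes on $S$-units. For a nonzero integer $y$ we have $\lambda(y)=\lim N^{-1}\log[y]_S\ge0$.

We use the following form of the Subspace Theorem [22]; see also [7, Chapter 7].

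**Theorem 4.2 (Schmidt, Schlickewei).** *For each $p\in S\cup\{\infty\}$, let $M_{1,p},\dots,M_{m,p}$ be linearly independent linear forms in $m$ variables. Assume that their coefficients are complex algebraic numbers for $p=\infty$, and rational numbers for $p\in S$. For every $\varepsilon>0$, the nonzero $\mathbf y\in\mathbb Z^m$ satisfying*
$$\prod_{p\in S\cup\{\infty\}}\ \prod_{i=1}^m|M_{i,p}(\mathbf y)|_p\le|\mathbf y|^{-\varepsilon}$$
*lie, if $m\ge2$, in finitely many proper subspaces of $\mathbb Q^m$.*

**Lemma 4.3.** *Let $U\subset\mathcal K$ be a finite-dimensional $\mathbb Q$-space spanned by $S$-integers. Then*
$$\operatorname{vol}(U_k,v)+\sum_{p\in S}\operatorname{vol}(U,v_p)\le0,$$
*where the first volume is taken over $k$ and the others over $\mathbb Q$.*

*Proof.* Let $\gamma$ denote the left-hand side, and let $y_1,\dots,y_m$ be a basis of $U$ made of $S$-integers. Multiplying $U$ by an $S$-unit does not change $\gamma$, so we may assume that the $y_i$ are integers. If $m=1$, then $\gamma=-\lambda(y_1)\le0$.

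Assume that $m\ge2$ and $\gamma>0$. Choose a basis of $U_k$ adapted to $v$ and, for each $p\in S$, a basis of $U$ adapted to $v_p$. Their elements are of the form $M_{i,p}(\mathbf y)$, with linear forms as in Theorem 4.2 which do not depend on $\nu$. For most $\nu$, the double product is at most $e^{-\gamma N/2}$, while $|\mathbf y|\le e^{O(N)}$.

By Theorem 4.2, most of the points $\mathbf y_\nu$ lie in a finite union of proper rational subspaces, and hence most of them lie in a single one. This contradicts the linear independence of $y_1,\dots,y_m$. ∎

## 5. Comparing a linear form with its conjugates

We keep the notation of Section 4. Let $\mathcal W\subset\mathcal K$ be a set of at most $K$ nonzero integers, each of absolute value at most $e^{\delta N}$. A *monomial of degree at most $D$* is the product of an $S$-unit of $\mathcal K$ and at most $D$ elements of $\mathcal W$, repetitions being allowed. Such a monomial $y$ is an $S$-integer and satisfies
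$$0\le\lambda(y)\le D\delta.\tag{5.1}$$
Let $R(D)$ be the $\mathbb Q$-span of these monomials. We have $R(D)R(D')\subset R(D+D')$.

**Lemma 5.1.** *Let $\xi_1,\dots,\xi_s$ be compressible. There are $S$ and $K$ such that, for every $\delta>0$ and every sequence $N$ tending to infinity, one can find $\mathcal W$ as above, an element $w\in\mathcal W$, and $a_1,\dots,a_s\in R(1)$ with*
$$|\xi_i-a_i/w|\le e^{-N},\qquad1\le i\le s.$$
*The set $S$ may be replaced by any larger finite set of primes.*

*Proof.* Apply Definition 2.1 to each $\xi_i$, with $\delta/s$ in place of $\delta$, and use the product of the $s$ denominators as a common denominator. For each large $\nu$, list the distinct integer coefficients and this denominator. The length of the list is bounded independently of $\delta$ and $\nu$. For fixed $\delta$, there are only finitely many possibilities for the numbers of terms and for the places of their coefficients in the list. One possibility occurs for most $\nu$. ∎

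In the next lemma, the point is that the degree bound does not depend on the number of $S$-units involved.

**Lemma 5.2.** *Let $e\ge1$ be an integer and let $\eta>0$. There is an integer $D_0=D_0(K,e,\eta)$ with the following property. For every finite subset $\Sigma$ of $R(e)$, there are nonzero finite-dimensional spaces $V\subset V'$, spanned by monomials of degree at most $D_0$, such that*
$$\Sigma V\subset V'\qquad\text{and}\qquad\dim V'\le(1+\eta)\dim V.$$

*Proof.* Choose an integer $J$ with $(1+\eta)^J\ge2(eJ+1)^K$, and put $D_0=eJ$. Express the elements of $\Sigma$ as linear combinations of monomials of degree at most $e$, and let $u_1,\dots,u_s$ be the $S$-units which occur. Let $V(D,E)$ be spanned by the products of at most $D$ elements of $\mathcal W$ and at most $E$ of the $u_i$. Then
$$\Sigma V(D,E)\subset V(D+e,E+1),\qquad\dim V(D,E)\le(D+1)^K\dim V(0,E).$$
Since $1\le\dim V(0,E)\le(E+1)^s$, there is $E$ with $\dim V(0,E+J)\le2\dim V(0,E)$. The spaces $V_j=V(ej,E+j)$ then satisfy $\dim V_J\le(1+\eta)^J\dim V_0$. So $V=V_j$ and $V'=V_{j+1}$ are suitable for some $j<J$. ∎

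**Proposition 5.3.** *Let $x_1,\dots,x_n\in\mathcal K$ be nonzero integers, let $a_1,\dots,a_n\in R(e)_k$, and assume that $\Lambda=\sum a_ix_i$ is nonzero. For every $\sigma\in G$ and $\eta>0$, we have*
$$v(\Lambda)-v(\sigma\Lambda)\le(1+\eta)\Big(\sum_{i=1}^n\lambda(x_i)+n\,D_0(K,e,\eta)\,\delta\Big).$$

*Proof.* Apply Lemma 5.2 to the set of coordinates of the $a_i$ in the basis $(\omega_l)$. Put
$$U=V'x_1+\dots+V'x_n,\qquad F=\Lambda V_k\subset U_k.$$
The sum defining $U$ need not be direct.

The map $\sigma$ is a semilinear bijection of $V_k$, so it permutes the bases of $V_k$. Hence $\operatorname{vol}(V_k,v\circ\sigma)=\operatorname{vol}(V_k,v)$. Multiplication by $\Lambda$ shifts $v$ by $v(\Lambda)$, and shifts $v\circ\sigma$ by $v(\sigma\Lambda)$. Therefore
$$\big(v(\Lambda)-v(\sigma\Lambda)\big)\dim V=\operatorname{vol}(F,v)-\operatorname{vol}(F,v\circ\sigma).\tag{5.2}$$

Define $v_0$ on $U_k$ by $v_0(\sum\omega_ly_l)=\min_lv(y_l)$, for $y_l\in U$. Its filtration is obtained from that of $(U,v)$ by extension of scalars. Thus $v_0$ is a valuation on the $k$-space $U_k$, and $\operatorname{vol}(U_k,v_0)=\operatorname{vol}(U,v)$. Moreover, $v_0\le v$ and $v_0\le v\circ\sigma$. By Lemmas 4.1 and 4.3, the right-hand side of (5.2) is at most
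$$\begin{aligned}
\operatorname{vol}(F,v)-\operatorname{vol}(F,v_0)&\le\operatorname{vol}(U_k,v)-\operatorname{vol}(U,v)\\
&\le-\sum_{p\in S}\operatorname{vol}(U,v_p)-\operatorname{vol}(U,v).
\end{aligned}\tag{5.3}$$

Take a basis of $V'$ made of monomials $y$ of degree at most $D_0$, and extract from the products $yx_i$ a basis $\mathcal B$ of $U$. By (4.1) and (5.1), the last member of (5.3) is at most
$$\sum_{z\in\mathcal B}\lambda(z)\le\dim V'\,\sum_{i=1}^n\big(\lambda(x_i)+D_0\delta\big).$$
Divide by $\dim V$ to conclude. ∎

*Proof of Theorem 2.3.* It suffices to show that, for every Galois number field $k$, the basis $(\omega_l)$ is linearly independent over $\mathbf L$. Suppose that $\sum\omega_l\xi_l=0$, with $\xi_l\in\mathbf L$ not all zero. After clearing denominators, the $\xi_l$ are compressible. The matrix $(\sigma\omega_l)_{\sigma,l}$ is invertible, so $\sum\sigma(\omega_l)\xi_l\ne0$ for some $\sigma\in G$.

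Take $S,K$ from Lemma 5.1. Choose $\delta$ with $2D_0(K,1,1)\delta<1$, and let $N_\nu=\nu$. Let $a_l/w$ be the resulting approximations to the $\xi_l$, and put $\Lambda=\sum\omega_la_l$. Then $v(\Lambda/w)\ge1$. On the other hand, $\sigma\Lambda/w$ has a nonzero limit, so $\Lambda\ne0$ and $v(\sigma\Lambda/w)=0$.

Proposition 5.3, with $n=1$, $x_1=1$ and $\eta=1$, gives $1\le2D_0(K,1,1)\delta$. This is a contradiction. ∎

*Proof of Theorem 2.4.* We may assume that $\varepsilon<1$. Multiplying all the $\theta_i$ by a nonzero element of $\mathbf L$, which only introduces a constant in (2.1), we may write
$$\theta_i=\sum_l\omega_l\xi_{il}$$
for a suitable $k$, with compressible $\xi_{il}\in\mathbf L$. Take $K$ from Lemma 5.1 for these numbers, and enlarge $S$ as that lemma requires. This preserves the solutions of (2.1).

The matrix $(\xi_{il})$ has rank $n$, since otherwise its rows, and hence the $\theta_i$, would be dependent over $\mathbf L$. As $(\sigma\omega_l)$ is invertible, it follows that
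$$\max_{\sigma\in G}\Big|\sum_{i,l}\sigma(\omega_l)\xi_{il}x_i\Big|\gg|\mathbf x|,\qquad\mathbf x\in\mathbb R^n.\tag{5.4}$$

Put $\eta=\varepsilon/(2n+2)$, and choose $\delta$ with $2nD_0(K,1,\eta)\delta<\eta$. Suppose that (2.1) has a sequence of solutions $\mathbf x$ with $H=|\mathbf x|$ tending to infinity. Put $N=(n+1)\log H$, let $a_{il}/w$ be the approximations given by Lemma 5.1, and set
$$\Lambda=\sum_{i,l}\omega_la_{il}x_i,\qquad\tau=\sum_i\lambda(x_i)\le1.$$
We have $\Lambda/w=\sum\theta_ix_i+O(H^{-n})$ and $\prod[x_i]_S\le H^n$. Hence (2.1) gives $|\Lambda/w|\prod[x_i]_S\ll H^{1-\varepsilon}$, so that
$$v(\Lambda/w)\ge\tau-\frac{1-\varepsilon}{n+1}.$$
By (5.4), some $\sigma\in G$ satisfies $|\sigma\Lambda/w|\gg H$ for most $\nu$. Thus $\Lambda\ne0$ and $v(\sigma\Lambda/w)\le-1/(n+1)$. We obtain
$$v(\Lambda)-v(\sigma\Lambda)\ge\tau+2\eta.$$
Proposition 5.3 bounds the left-hand side by $(1+\eta)(\tau+nD_0\delta)<\tau+2\eta$, a contradiction.

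For the last assertion, apply the result with $S$ empty to each nonempty subfamily of $(\theta_i)$, and note that $\sum\theta_ix_i\ne0$ for $\mathbf x\neq0$. ∎

## 6. Systems of linear forms

This section proves Theorem 2.7. We multiply the $L_i$ by a nonzero element of $\mathbf L$, and allow a constant factor in the inequalities. We may then assume that all coefficients have the form $\sum\omega_l\xi_l$, with compressible $\xi_l\in\mathbf L$.

By Theorem 2.3, each $\sigma\in G$ extends to an automorphism of $\mathbf Lk$ fixing $\mathbf L$, and then to an automorphism of $\mathbb C$. Define $c_\sigma(E)$ in the same way as $c(E)$, using the forms $\sigma L_i$.

**Lemma 6.1.** *Under the hypothesis of Theorem 2.7, every nonzero subspace $E$ of $\mathbb C^n$ satisfies $c_\sigma(E)<0$ for some $\sigma\in G$.*

*Proof.* Let $Z_t$ be the common kernel of the $L_i$ with $c_i\le t$. The minimum defining $c(E)$ is reached by selecting the forms greedily, in increasing order of the $c_i$. So, for $T<\min c_i$,
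$$c(E)=T\dim E+\int_T^\infty\dim(E\cap Z_t)\,dt.$$
It follows that $c(E+E')+c(E\cap E')\ge c(E)+c(E')$. The same inequality holds for $\bar c=\sum_\sigma c_\sigma$.

The ratio $\bar c(E)/\dim E$ takes finitely many values on nonzero subspaces. By the last inequality, the subspaces at which it is maximal are closed under sums. Let $E_0$ be the largest of them.

An automorphism of $\mathbb C$ fixing $\mathbf L$ permutes the systems $(\sigma L_i)_i$, and so preserves $\bar c$ and $E_0$. Hence $E_0$ is defined over $\mathbf L$. This gives $c_\sigma(E_0)=c(E_0)<0$ for every $\sigma$. Therefore $\bar c(E)<0$ for every nonzero $E$. ∎

*Proof of Theorem 2.7.* Replacing $Q$ by a power of itself, we may assume that $|c_i|\le1/2$ for all $i$. Choose $\kappa\in(0,1]$ such that every negative subsum of the $c_i$ is at most $-\kappa$, and put $\eta=\kappa/(2n)$. Take $S,K$ from Lemma 5.1 for the numbers $\xi_l$ occurring in the coefficients.

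For an integer $D\ge1$, put
$$e(D)=n^2D+1,\qquad f(D)=nD+D_0(K,e(D),\eta).$$
Define $D^{(0)}=1$ and $D^{(j+1)}=f(D^{(j)})$. Let $D^*$ be an upper bound for $D_0(K,e(D),\eta)$ and $D_0(K,ne(D),1)$, where $D$ runs through $D^{(0)},\dots,D^{(n-1)}$. Choose $\delta<\kappa/(8nD^*)$.

Suppose that there are nonzero solutions $\mathbf x$ for a sequence of values of $Q$ tending to infinity, and put $N=\log Q$. Since $|\mathbf x|\ll Q^{1/2}$, we have $v(x_j)\ge-1$. Lemma 5.1 gives a matrix $A$ over $R(1)_k$ such that $A/w$ differs by $O(Q^{-1})$ from the matrix of the $L_i$, and likewise for the conjugate matrices. The error in evaluating the forms at $\mathbf x$ is $O(Q^{-1/2})$, so
$$v\big((A\mathbf x)_i\big)\ge v(w)-c_i,\qquad1\le i\le n.\tag{6.1}$$

We first select independent coordinates. Call $J\subset\{1,\dots,n\}$ *$D$-free* if the $x_j$, $j\in J$, satisfy no nontrivial linear relation with coefficients in $R(D)$. The largest size of a $D$-free set lies between $1$ and $n$, and does not increase with $D$. So it takes the same value $r$ at $D$ and at $f(D)$, for some $D=D^{(j)}$ with $j<n$.

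Let $J$ be $f(D)$-free of size $r$. For $i\notin J$, there is a relation over $R(D)$ between $x_i$ and the $x_j$, $j\in J$, in which the coefficient of $x_i$ is nonzero. Let $\Delta_0$ be the product of these coefficients. Then
$$\Delta_0\mathbf x=B\mathbf x_J,$$
where $B$ is an $n\times r$ matrix of rank $r$ over $R(nD)$.

Choose a set $J'$ of $r$ rows for which $\Delta=\det B_{J'}$ has maximal absolute value for most $\nu$. Since $\Delta_0\mathbf x_{J'}=B_{J'}\mathbf x_J$, the set $J'$ is $(f(D)-nD)$-free. Cramer's rule gives
$$\Delta\,\mathbf x=B'\mathbf x_{J'},\qquad B'=B\operatorname{adj}(B_{J'}).$$
The entries of $B'$ are zero or, up to sign, maximal minors of $B$. So they lie in $R(n^2D)$ and have absolute value at most $|\Delta|$. The matrix $B'/\Delta$ therefore has a real limit, which has rank $r$ because it contains an identity block. Let $E$ be the complex span of the columns of this limit.

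By Lemma 6.1, there are $\sigma\in G$ and a set $I$ of size $r$ such that the $\sigma L_i$, $i\in I$, are independent on $E$ and $\sum_{i\in I}c_i\le-\kappa$. Let $A_I$ consist of the rows of $A$ indexed by $I$, and put
$$g=A_IB',\qquad\Theta=w\Delta,\qquad\mathbf y=g\,\mathbf x_{J'}=\Delta A_I\mathbf x.$$
The entries of $g$ lie in $R(e(D))_k$, and (6.1) gives
$$\sum_{i\in I}v(y_i)\ge r\,v(\Theta)+\kappa.\tag{6.2}$$

The matrix $g/\Theta$ is bounded, and $\sigma g/\Theta$ has an invertible limit. Hence $\det g\ne0$ and $v(\sigma\det g)=r\,v(\Theta)$. Proposition 5.3, applied to the single term $\Lambda=\det g$ with $x_1=1$ and $\eta=1$, gives
$$v(\det g)\le r\,v(\Theta)+2D^*\delta.$$
So the entries of $g^{-1}$ have valuation at least $-v(\Theta)-2D^*\delta$. For a row vector $\mathbf m$ over $\mathcal K_k$, write $v(\mathbf m)=\min v(m_i)$. We conclude that
$$v(\mathbf mg)\le v(\mathbf m)+v(\Theta)+2D^*\delta.\tag{6.3}$$

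We now compare volumes. Apply Lemma 5.2, with $e(D)$ and $\eta$, to the coordinates of the entries of $g$. Since $J'$ is $D_0(K,e(D),\eta)$-free, the sum
$$U=\bigoplus_{j\in J'}V'x_j$$
is direct. Define a valuation $v'\le v$ on $U_k$ by $v'(\mathbf m\,\mathbf x_{J'})=v(\mathbf m)-1$. As $g$ is invertible, the sum $F=\sum_{i\in I}V_k\,y_i\subset U_k$ is also direct. From (4.1), (6.2) and (6.3) we get
$$\begin{aligned}
\operatorname{vol}(F,v)&\ge r\operatorname{vol}(V_k,v)+\big(r\,v(\Theta)+\kappa\big)\dim V,\\
\operatorname{vol}(F,v')&\le r\operatorname{vol}(V_k,v)+r\big(v(\Theta)+2D^*\delta-1\big)\dim V.
\end{aligned}$$
Also, $\operatorname{vol}(U_k,v')=r\operatorname{vol}(V'_k,v)-r\dim V'$. Lemma 4.1 and the bound $\dim V'\le(1+\eta)\dim V$ now give
$$\operatorname{vol}(U_k,v)\ge r\operatorname{vol}(V'_k,v)+(\kappa-r\eta-2rD^*\delta)\dim V.$$

Since the $x_j$ are integers, $\operatorname{vol}(U,v_p)\ge r\operatorname{vol}(V',v_p)$ for $p\in S$. Applying (4.1) and (5.1) to a monomial basis of $V'$, we find
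$$\operatorname{vol}(V'_k,v)+\sum_{p\in S}\operatorname{vol}(V',v_p)\ge-D^*\delta\dim V'\ge-2D^*\delta\dim V.$$
Altogether,
$$\operatorname{vol}(U_k,v)+\sum_{p\in S}\operatorname{vol}(U,v_p)\ge(\kappa-n\eta-4nD^*\delta)\dim V>0.$$
This contradicts Lemma 4.3. ∎

## 7. Remaining proofs

*Proof of Corollary 2.5.* For $d<m$, the numbers $1,\theta,\dots,\theta^d$ are linearly independent over $\mathbf L$. Theorem 2.4 gives $w_d(\theta)\le d$, and Dirichlet's theorem gives equality. Then $w_d^*(\theta)=d$, by the inequalities
$$\frac{w_d}{w_d-d+1}\le w_d^*\le w_d,$$
the first of which is due to Wirsing; see [8, Chapter 3]. The case $d=1$ gives $\mu(\theta)=2$. By Theorem 2.3, an algebraic number $\alpha$ has the same degree over $\mathbf L$ as over $\mathbb Q$. This is also the degree of $\alpha+\xi$ and of $\alpha\xi$ over $\mathbf L$.

For the last assertion, take $\mathbf L=\mathbb Q(\xi)$. By Theorem 2.3, $\xi$ is transcendental. So $\phi(\xi)$ lies in $\mathbf L$ only if $\phi\in\mathbb Q(X)$. ∎

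*Proof of Theorem 2.6.* We may assume that $\varepsilon<1$. Write $\theta=\xi_0^{-1}\sum\omega_l\xi_l$, with compressible $\xi_0,\xi_l\in\mathbf L$. There is $\sigma\in G$ such that
$$\theta'=\xi_0^{-1}\sum_l\sigma(\omega_l)\xi_l\ne\theta,$$
for otherwise averaging over $G$ would give $\theta\in\mathbf L$.

Suppose that there is a sequence of solutions $q$ tending to infinity. Let $p$ be the nearest integer to $q\theta$, and put $N=2\log q$. Read the digits of $q$ from right to left and append infinitely many zeros. The resulting word has at most $(A+1)n$ factors of length $n$, so Lemma 3.2 applies to it with $r=b$.

Together with Lemma 5.1, this gives $S$ and $K$ with the following property. For every $\delta>0$, there are a set $\mathcal W$ as in Section 5, elements $w,w'\in\mathcal W$, and $a,a_0,a_l\in R(1)$, such that
$$q=a/w',\qquad|\xi_0-a_0/w|\le q^{-2},\qquad|\xi_l-a_l/w|\le q^{-2}.$$
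Put
$$\Lambda=a\sum_l\omega_la_l-a_0w'p.$$
This is a linear form in the nonzero integers $1$ and $p$, with coefficients in $R(2)_k$. We have
$$\frac{\Lambda}{ww'}=\xi_0(q\theta-p)+O(q^{-1}),\qquad\frac{\sigma\Lambda}{ww'}=\xi_0(\theta'-\theta)q+O(1).$$
Hence $\Lambda\ne0$ and $v(\Lambda)-v(\sigma\Lambda)\ge(1+\varepsilon)/2$. Since $\lambda(p)\le1/2$, Proposition 5.3 gives
$$\frac{1+\varepsilon}2\le(1+\eta)\Big(\frac12+2D_0(K,2,\eta)\,\delta\Big).$$
This is false for $\eta=\varepsilon/2$ and $\delta$ small enough. ∎
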